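\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{step}{Step}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\size}{\operatorname{size}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\bC}{\mathbb C}\newcommand{\bD}{\mathbb D}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
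\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Stability Conditions on K3 Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the whole space of stability conditions on a K3 category is connected and contractible. This applies to the Kuznetsov components of all smooth cubic fourfolds and Gushel--Mukai fourfolds and sixfolds, and to all twisted K3 surfaces. The proof rests on an inequality between masses and dimensions of Hom spaces, and on a generic vanishing theorem for semistable objects.
\end{abstract}

\section{Introduction}

Bridgeland \cite{B07} attached to a triangulated category a complex manifold of stability conditions. For a projective K3 surface he found a component which covers a period domain, and conjectured that it is simply connected and preserved by all autoequivalences \cite{B08}. For the local models given by $A_n$-singularities, Ishii, Ueda and Uehara \cite{IUU} proved more: the \emph{entire} space is connected and simply connected. We prove this stronger statement in the global case, commutative or not.

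Let $\cT$ be an admissible subcategory of the derived category of a smooth complex projective variety, with Serre functor $[2]$. Let $\Lambda$ be its numerical Grothendieck group with the pairing $(v,w)=-\chi(v,w)$. A \emph{root} is a class with $v^2=-2$. We write $\Stab\cT$ for the space of numerical stability conditions with the support property. Let $P_0\subset\Lambda_\bC=\Hom(\Lambda,\bC)$ be the set of $Z=x+iy$ such that $x,y$ span a positive definite plane and $Z$ kills no root. We call $\cT$ a \emph{K3 category} if:
\begin{itemize}
\item[(K1)] $\Lambda$ is even of signature $(2,n)$.
\item[(K2)] Some component $\Stab^\dagger\cT$ is a covering space of a component of $P_0$.
\item[(K3)] For $\tau\in\Stab^\dagger\cT$, the semistable objects of a given class and phase form a bounded family. If $v$ is primitive, $v^2>0$, and $\tau$ is on no wall for $v$, then there are infinitely many stable objects of class $v$ and of one phase.
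\end{itemize}
These conditions are known for twisted projective K3 surfaces \cite{B08,HMS,BM}, and for the Kuznetsov components of smooth cubic fourfolds \cite[\S29]{BLMNPS} and Gushel--Mukai fourfolds and sixfolds \cite{PPZ}. Our main result is the following:

\begin{theorem}\label{main}
For every K3 category $\cT$, the space $\Stab\cT$ is connected and contractible.
\end{theorem}

In particular, both halves of Bridgeland's conjecture hold for all these categories.

Bayer and Bridgeland \cite{BB} proved the conjecture for K3 surfaces of Picard rank one. Ouchi \cite{O} showed that the autoequivalences of a twisted K3 surface act transitively on the components, and he reports unpublished proposed proofs of the conjecture for K3 surfaces. Fan, Lee and Li \cite{FLL} reduced the contractibility of $\Stab^\dagger\cT$ to the convexity of masses on a metric completion, and announced a proof of that convexity. We therefore claim no priority for the contractibility of the single component $\Stab^\dagger\cT$. We give a complete proof of it, which uses masses on the period domain as they do, but needs no convexity on the completion. The principal new assertion is that \emph{there is no other component}.

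The arguments for connectedness in \cite{BB,O}, and for the resolution in \cite{IUU}, start from skyscraper sheaves. A Kuznetsov component need not contain any isotropic class, so we proceed differently. We minimize the mass of an object $E$ on an arbitrary component, and show that at the minimum all masses are bounded by dimensions of Hom spaces, which do not depend on the component. We then construct objects $E$ for which this bound is asymptotically sharp, and this forces the component to be $\Stab^\dagger\cT$.

The minimum may lie over a root hyperplane, where an ADE subcategory $\cC$ is massless. The first order behaviour of a mass there is a function on $\Stab\cC$ attached to a filtered module. Both parts of Theorem \ref{main} are reduced to a splitting lemma for such modules.

Section \ref{gen} fixes notation, and \S\ref{filt} treats filtered modules. In \S\ref{near} we expand masses near root hyperplanes. Contractibility is proved in \S\ref{contr} and connectedness in \S\ref{conn}.

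\section{Generalities}\label{gen}

Cones and filtrations of Hom complexes are formed in dg enhancements. We write $\hom=\dim\Hom$.

\subsection{Stability conditions and truncations}

Suppose that the Serre functor is $[2]$. Then stable objects satisfy $v^2\ge-2$, and between non-isomorphic stable objects of one phase there is only $\Ext^1$. Consecutive Harder--Narasimhan phases of an indecomposable object differ by at most $1$. For any bounded $t$-structure,
\begin{equation}\label{real}
\hom^{k+1}(G,A)\ge\sum_j(H^jG,H^{j+k}A).
\end{equation}
Indeed, the spectral sequence computing $\Hom^*(G,A)$ has three columns, so its $\Ext^1$ column survives.

\begin{lemma}\label{trunc}
Let $X=\tau_{\le0}$ be the truncation of a $t$-structure, $y$ a real linear form on the Grothendieck group which is non-negative on the heart, and $E'\to E\to E''$ a triangle. Then:
\begin{enumerate}
\item $y(XE)\le y(XE')+y(XE'')$.
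\item If $y(\tau_{\ge2}E')=y(\tau_{\le-1}E'')=0$, then $y(XE)\ge y(E')$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $[XE]=[XE']+[XE'']-[I]$, where $I$ is the image of $H^0E''\to H^1E'$. This gives (i). In (ii) it gives $y(XE)=y(E')+y(H^1E')+y(H^0E'')-y(I)$.
\end{proof}

For $\sigma=(Z,\cP)$, let $X^\sigma_\theta E$ be the part of $E$ with phases $>\theta$. The \emph{mass} $m_E(\sigma)$ is the sum of $|Z(A)|$ over the stable factors $A$ of $E$. For $N\gg0$ it equals
\begin{equation}\label{mass}
\Re\bigl(e^{i\pi N}Z(E)\bigr)+\pi\int_{-N}^\infty\Im\bigl(e^{-i\pi\theta}Z(X_\theta^\sigma E)\bigr)\,d\theta .
\end{equation}
We write $d(\sigma,\tau)$ for the distance between slicings. If $d(\sigma,\tau)<1$ and the central charges agree, then $\sigma=\tau$ \cite[Lemma 6.4]{B07}.

\subsection{ADE categories}

An \emph{ADE category} $\cC$ is a category generated by an ADE configuration of $2$-spherical objects $S_i$. Its root system $R$ may be reducible or empty. By \cite[Theorem 1.1]{LW}, it is the perfect derived category of a graded zigzag algebra $B$. Let $\cM\supset\cC$ be the derived category of finite-dimensional dg $B$-modules. By Koszul duality, $\cM$ is the perfect derived category of the derived preprojective algebra $\Pi$. Put $\bar\cM=\cM/\cC$. We use the following known facts.
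\begin{itemize}
\item $\Stab\cC$ is contractible, and is the universal cover of the complement of the root hyperplanes in $\Hom(\bZ R,\bC)$ \cite{B09,BT,BDL}.
\item Every bounded heart $H$ of $\cC$ is the image of the standard one under a braid \cite[Corollary 1.4]{HW}. Hence its $t$-structure extends to $\cM$, with the same heart.
\item $\Hom(S,Q)\cong\Hom^2(Q,S)^*$ for $S\in\cC$ and $Q\in\cM$. Linear duality is an anti-equivalence of $\cM$ preserving $\cC$.
\item The functor $\operatorname{add}\Pi\to\bar\cM$ is an equivalence, and $\bar\cM$ is Hom-finite and $1$-Calabi--Yau \cite{A}, \cite[Theorem 5.8]{IY}.
\end{itemize}
We need the last duality on the level of complexes. Let $L$ and $\bar L$ be the Hom complexes of $\cM$ and $\bar\cM$. There is a triangle $L_\cC\to L\to\bar L$, where
\[
L_\cC(Q,Q')=Q'\otimes^{\mathbb L}_B\RHom(Q,B).
\]
Since $B\cong B^*[-2]$, this complex is dual to $L(Q',Q)[2]$. Pairing with the identity gives Amiot's trace $\bar L(Q,Q)\to\bC[-1]$. By construction, the images of $H^0L(Q,Q')$ and $H^1L(Q',Q)$ in the cohomology of $\bar L$ are annihilators of each other.

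If $\cC$ lies in a category with Serre functor $[2]$, then $\RHom(\bigoplus S_i,-)$ \emph{restricts} that category to $\cM$. It preserves Hom spaces from $\cC$ and, by duality, to $\cC$. The class $[Q]\in\bQ R$ of $Q\in\cM$ is defined by $\chi(S_i,[Q])=\chi(S_i,Q)$.

We say that $Q$ has \emph{$H$-amplitude} $[l,u]$ if $\Hom^k(Q,H)=0$ for $k\notin[l,u]$. Then $Q\in\cM^{\le-l}$ and $\Hom^{>u}(Q,\cM^{\le0})=0$. We write $H\to H'$ if $H'$ is a tilt of $H$ lying between $H$ and $H[1]$. The next lemma is a variant of the shrinking argument of \cite{HW}.

\begin{lemma}\label{descent}
Assume $\Hom^{>0}(Q',Q')=0$.
\begin{enumerate}
\item Let $Q$ have $H$-amplitude $[1,1]$, and assume $\Hom^{>0}(Q,Q')=\Hom^{>1}(Q',Q)=0$. Then a chain of tilts, along which $Q$ keeps its amplitude, leads to a heart for which $Q'$ has amplitude $[1,2]$.
\item If $Q'$ has $H$-amplitude $[1,2]$, it has $H'$-amplitude $[1,1]$ for some $H\to H'$.
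\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q'$ have amplitude $[l,u]$ with $l<u$, and suppose $\Hom^{1-l}(Q,Q')=0$. Let $(\mathcal X,\mathcal Y)$ be the torsion pair of $H$ generated by $M=H^{-l}Q'$. The functor $\Hom^1(Q,-)$ is exact on $H$ and kills $M$, so it kills $\mathcal X$. The functor $\Hom^u(Q',-)$ is right exact on $H$, and $\Hom^u(Q',M)$ is a quotient of $\Hom^{u-l}(Q',Q')=0$. So it also kills $\mathcal X$. For the heart $\langle\mathcal Y,\mathcal X[-1]\rangle$, the amplitudes are therefore $[1,1]$ and $[l+1,u]$. Dually, we can lower $u$ if $\Hom^{u-1}(Q',Q)=0$. This proves (i), and (ii) is the case $Q=0$.
\end{proof}

\section{Filtered modules}\label{filt}

\subsection{The category $\cW$}

Fix a finite subset of $\bR/\bZ$, and call the real numbers over it \emph{labels}. Consider objects of $\cM$ with a finite descending filtration whose graded pieces are indexed by labels. The complexes $L_\cC,L,\bar L$ between two such objects are filtered by the \emph{gap}, which is the label in the target minus the label in the source. Subscripts $>s$, $\le s$ and so on denote the resulting subcomplexes and quotients.

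Let $\mathcal N$ consist of the filtered objects with graded pieces in $\cC$ and underlying object zero. Let $\cW=\cW(\cC)$ be the Verdier quotient by $\mathcal N$. Its Hom complex is
\[
\operatorname{fibre}\bigl(L(F,G)\to\bar L(F,G)_{<0}\bigr).
\]
Indeed, this bimodule vanishes on $\mathcal N$, and it differs from $L_{\ge0}$ by $(L_\cC)_{<0}$, which is a colimit of functors represented by objects of $\mathcal N$. Thus $\cW$ is the fibre product whose objects are objects of $\cM$ with a filtration of their image in $\bar\cM$. It is Hom-finite and Krull--Schmidt.

We write $\gr F$ for the associated graded object in $\bar\cM$. The objects with $\gr F=0$ form a copy of $\cC$. Let $Q(a)$ be $Q\in\cM$ with the single label $a$. Let $F\{k\}$ be $F[k]$ with all labels raised by $k$. Put
\[
\size F=\hom_{\bar\cM}(\Pi,\gr F),\qquad e(F,G)=\sum_k\hom^1_\cW(F,G\{k\}).
\]
The sum is finite, since $L$ is bounded above and $L_\cC$ is bounded below. We call $F$ \emph{rigid} if $e(F,F)=0$, and \emph{elementary} if $F$ and $\gr F$ are indecomposable. A rigid elementary object is called a \emph{vertex}. It has the form $Q(a)$ with $\Hom^{>0}(Q,Q)=0$.

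\subsection{Splitting lemma}

\begin{lemma}\label{dual}
Let $\eta\colon\gr G\to\gr F[1]$ preserve labels, and assume that $\eta\circ\gr\varphi$ has trace zero for all $\varphi\in\Hom_\cW(F,G)$. Then $\eta$ lifts to $\Hom^1_\cW(G,F)$.
\end{lemma}

\begin{proof}
Put $A=\bar L(F,G)$ and $A'=\bar L(G,F)$. The trace pairing is filtered and is perfect on graded pieces, so $H^1(A'_{\le0})=H^0(A_{\ge0})^*$. The form on $H^0(A_{\ge0})$ given by $\eta$ kills every class whose image in $H^0A$ comes from $H^0L(F,G)$. So it is induced by a form on $H^0A$ killing the image of $H^0L(F,G)$, that is, by some $b\in H^1L(G,F)$. Now $b$ and $\eta$ agree in $H^1(A'_{\le0})$, and the Hom complex of $\cW$ is the fibre product of $L(G,F)$ and $A'_0$ over $A'_{\le0}$.
\end{proof}

A real function $f$ on the objects of $\cW$ is \emph{admissible} if it satisfies the following conditions. It is additive on direct sums, subadditive on triangles and invariant under $\{1\}$. It satisfies $f\ge-c\cdot\size$ for some $c$. On elementary objects it takes finitely many values below any bound.

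\begin{lemma}\label{split}
\begin{enumerate}
\item An admissible function which is non-negative on elementary objects is non-negative.
\item If two admissible functions are both negative at some object, they are both negative at a rigid direct sum of vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $F$ be indecomposable, and suppose that $\gr F$ has $m\ge2$ indecomposable summands. Since $\End F$ is local, we can choose the summands so that every $\gr\varphi$ is triangular modulo the radical, with equal diagonal entries $\varphi_{jj}\in\bC$. Take non-zero $c_j$ with $\sum c_j=0$. The form $\sum c_j\varphi_{jj}$ is represented by a diagonal $\eta$ with $m$ non-zero entries. By Lemma \ref{dual}, $F$ has a self-extension $F'$ with
\[
\size F'\le2\size F-2m\le(2-\epsilon)\size F,
\]
where $\epsilon>0$ depends only on $R$. Suppose that $\mu=\inf f/\size$ is negative. Then $2f(F)\ge f(F')\ge(2-\epsilon)\mu\size F$ for all such $F$, and $f\ge0$ on the other indecomposable objects. This contradicts the definition of $\mu$.

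(ii) Among the vectors $(f_1,f_2)/\size$ of elementary objects, finitely many are minimal. So their convex hull plus $\bR_{\ge0}^2$ is a polyhedron. It meets the open negative quadrant, by (i) and separation, and hence so does one of its bounded faces. This gives $\alpha_1,\alpha_2,r>0$ such that $\ell=\alpha_1f_1+\alpha_2f_2+r\size$ is non-negative, and an object $F_0$ with $\ell(F_0)=0$ and $f_1(F_0),f_2(F_0)<0$.

The objects with $\ell=0$ are closed under summands and extensions. The functions $f_1,f_2,\size$ are additive on such extensions, so these split on $\gr$. By the proof of (i), an indecomposable object with $\ell=0$ is elementary or lies in $\cC$, and in the second case $f_1=f_2=0$ on it.

Start from $F=F_0^{\oplus2}$. If $Q,Q'$ are two distinct indecomposable summands with $\Hom^1(Q,Q'\{k\})\ne0$, replace them by a non-split extension. This lowers $e(F,F)$. So the process stops, and we then discard the summands in $\cC$. Each remaining summand has, up to $\{k\}$, the same $\gr$ as another one. By Lemma \ref{dual}, the isomorphism of $\gr$ lifts in both directions, so the two are isomorphic. Hence $F$ is rigid.
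\end{proof}

\subsection{Masses of filtered modules}

For $\theta\in\bR$ and a heart $H$, consider the subcategories
\begin{align*}
&\{F\mid\gr F\text{ has labels}>\theta,\ \Hom^{<0}(F,H)=0\},\\
&\{G\mid\gr G\text{ has labels}\le\theta,\ \Hom^{\le0}(H,G)=0\}.
\end{align*}
They form a $t$-structure on $\cW$ with heart $H$. Orthogonality holds because $\Hom_\cW(F,G)=H^0L_\cC(F,G)=\Hom_\cM^2(G,F)^*=0$. To truncate an object, take its filtration step at $\theta$ and remove $\tau_{\ge1}$ of it, which lies in $\cC$. Then perform the dual operation on the quotient.

For $\sigma\in\Stab\cC$, let $X^\sigma_\theta$ be the truncation for $\theta$ and $H=\cP(\theta,\theta+1]$. Define $g_F(\sigma)$ by \eqref{mass}. This function is continuous and positively homogeneous, and it may be negative. The jumps of $X_\theta^\sigma F$ give
\begin{equation}\label{factors}
g_F(\sigma)=\sum_j|Z(A_j)|+\sum_a\Re\bigl(e^{-i\pi a}Z(Q_a)\bigr).
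\end{equation}
Here the $A_j$ are stable objects of $\cC$. The \emph{labelled factor} $Q_a$ lifts $\gr_aF$ and has amplitude $[1,2]$ for $\cP[a-1,a)$.

Up to a braid, $Q_a[-1]$ is the cone of a radical map in $\operatorname{add}\Pi$. This map stays radical in $\bar\cM$, so its source and target have at most $\size Q_a(a)$ summands each. Hence $[Q_a]$ lies in a finite set, and its norm is bounded by a constant times its size. Together with Lemma \ref{trunc}(i), this shows that $F\mapsto g_F(\sigma)$ is admissible and that $g_F\ge-c\,|Z|\size F$.

We denote by $\cG(\cC)$ the set of non-negative real combinations of the functions $g_F$.

\section{Masses near root hyperplanes}\label{near}

We treat two cases together. In each there is a covering $\pi\colon\cS\to\bD^\circ$ of the complement of the root hyperplanes in a symmetric space $\bD$.
\begin{itemize}
\item \emph{Global case.} $\bD$ is a component of the space of oriented positive planes in $\Lambda_\bR$. The space $\cS$ is the quotient by $\widetilde{GL}{}^+_2(\bR)$ of a component of the preimage of $P_0$ in $\Stab\cT$. It is a covering by the argument of \cite[Proposition 8.3]{B08}. We normalize $x,y$ to be orthonormal, so that $m_E$ is a function on $\cS$.
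\item \emph{Local case.} $\bD=\Hom(\bZ R,\bC)$ with its invariant Euclidean metric, $\cS=\Stab\cC$, and $m_E=g_E$ for $E\in\cW$.
\end{itemize}

\subsection{Convexity}

Let $v_j,\phi_j$ be the classes and phases of the factors of $E$ at $\sigma$, a labelled factor having its label as phase. Lemma \ref{trunc}(ii) and \eqref{mass} give
\begin{equation}\label{support}
m_E(\tau)\ge\sum_j\Re\bigl(e^{-i\pi\phi_j}Z_\tau(v_j)\bigr)\quad\text{if }d(\sigma,\tau)<1,
\end{equation}
with equality at $\tau=\sigma$. In the global case, a geodesic has a parallel frame with $x''=\lambda^2x$ and $y''=\mu^2y$. The right-hand side then has second derivative
\begin{equation}\label{hess}
\sum_j\frac{\lambda^2x(v_j)^2+\mu^2y(v_j)^2}{|Z(v_j)|}\ge0
\end{equation}
at $\sigma$. In the local case it is linear. So $m_E$ is convex along geodesics in $\cS$. The global case of this is \cite[Proposition 3.7]{FLL}.

\subsection{Massless subcategories}

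For $a\in\bD$, let $R_a$ be the finite set of roots killed by $Z_a$. Only finitely many classes with $v^2\ge-2$ have $|Z_a(v)|$ below a given bound. So there are a ball $O_a$ around $a$ and constants $\eta,c$ such that on $O_a$ we have $|Z(\alpha)|<\eta$ for $\alpha\in R_a$, while $|Z(v)|>4\eta$ and $\|v\|\le c|Z(v)|$ for all other non-zero $v$ with $v^2\ge-2$. Call a stable object \emph{light} if its class is in $R_a$.

A \emph{point $p$ over $a$} is a component $U_p$ of $\pi^{-1}(O_a)$. Each $\sigma\in U_p$ is the end of a \emph{ray} $\sigma_t$, $0<t\le1$, which lifts the geodesic from $a$. In the global case we transport a frame radially from $a$, and regard $U_p$ as a component of the preimage of these frames in $\Stab\cT$. The proof of Lemma \ref{expand} shows that no shift preserves this component, which justifies the identification.

\begin{lemma}\label{light}
The light objects generate an ADE category $\cC_p$, independent of $\sigma\in U_p$, to which $\sigma$ restricts. Let $R_p\subset R_a$ be its root system. In the local case, and in the case of $\Stab^\dagger\cT$, we have $R_p=R_a$ and $U_p$ is contractible.
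\end{lemma}

\begin{proof}
First take $\sigma$ with $Z$ real on $R_a$. The light objects of phase $0$ have non-negative mutual pairings and positive charges. So they form an ADE configuration, and $\sigma$ restricts to the category $\cC_p$ which they generate.

Suppose that the assertion holds at $\sigma$, and let $\tau$ be within a small fixed distance of $\sigma$ in Bridgeland's metric. A $\tau$-light object has $\sigma$-mass $<2\eta$, so it lies in $\cC_p$. Deform $\sigma|_{\cC_p}$ to a nearby $\tau'$ with the central charge of $\tau$. A $\tau'$-stable object has $\tau$-mass $<4\eta$, so its $\tau$-factors lie in $\cC_p$. It is then $\tau$-semistable, for otherwise its top factor would destabilize it for $\tau'$. Thus $\tau$ restricts to $\tau'$, and the first assertion follows.

If $\alpha\in R_a\setminus R_p$, then the support property holds uniformly near a general point of $\alpha^\perp$. The component then extends over that point, which is impossible in the two cases named.

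Let $Z'$ be the derivative of a ray at $t=0$. Then $w=Z'|_{R_p^\perp}$ is tangent to $\bD_p=\{Z|_{R_p}=0\}$, and $t^{-1}\sigma_t|_{\cC_p}$ tends to some $\sigma'\in\Stab\cC_p$. The map $\sigma\mapsto(w,\sigma')$ is a covering of the set of pairs of norm less than the radius of $O_a$, with the hyperplanes of $R_a\setminus R_p$ removed. If $R_p=R_a$, this set is contractible and the map is a homeomorphism.
\end{proof}

\subsection{Expansion lemma}

\begin{lemma}\label{expand}
Given $E$ and $p$, there are $E_p\in\cW(\cC_p)$ and finitely many rational classes $v_j\in R_p^\perp$ with phases $\phi_j$ such that along every ray
\[
m_E(\sigma_t)=\sum_j\Re\bigl(e^{-i\pi\phi_j}(Z_a+tw)(v_j)\bigr)+t\,g_{E_p}(\sigma')+o(t).
\]
Apart from labelled factors, $Z_a(v_j)\in\bR_{>0}e^{i\pi\phi_j}$. For fixed $a$ and $c$, the limits $m_E(p)$ take finitely many values below $c$, and there is $c'$ such that
\[
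m_E(p)\le m_E(\sigma)+c'\operatorname{dist}(\pi\sigma,a)
\]
for all $p$ over $a$ and all $\sigma\in U_p$ with $m_E(\sigma)\le c$.
\end{lemma}

\begin{proof}
Along a ray of length $\delta$, the number $|Z_t(\alpha)|$ increases for $\alpha\in R_a$, and the logarithmic derivative of $Z_t$ on other stable classes is $O(\delta)$. So \eqref{support} gives $dm_E/dt\ge-c_1\delta(m_E+c_1)$, and hence $m_E(\sigma_t)\le m_E(\sigma)+c'\delta$.

In particular, along a compact family of rays the factors of $E$ have classes in a finite set. On one ray the order of the corresponding phases is constant for small $t$, by analyticity. Since stability is open, the filtration of $E$ is then constant too. This proves the last sentence of the lemma.

Fix one ray, and label the factors by their limit phases. Let $E_p$ be the restriction of this filtered object, and let the $v_j$ be the projections to $R_p^\perp$ of the classes of the factors not in $\cC_p$.

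Let $\theta$ be neither a label of $E$ nor the phase of a non-zero value of $Z_a$ on the lattice. Join our ray to another one by a path of rays. For small $t$, all factors with phase near $\theta$ are light. For nearby points $\sigma,\tau$ of the path, consider the maps
\[
X^\sigma_{\theta+2\epsilon}E\to X^\tau_{\theta+\epsilon}E\to X^\sigma_\theta E\to X^\tau_{\theta-\epsilon}E .
\]
Any two consecutive ones compose to an isomorphism modulo $\cC_p$, so each is such an isomorphism. Hence $X_\theta E\to E$ changes only by objects of $\cC_p$. On the second ray, for almost all $\theta$, its restriction has the vanishing properties which characterize $X_\theta^{\sigma'}E_p$. Therefore
\[
[X_\theta^{\sigma_t}E]=\sum_{\phi_j>\theta}v_j+[X^{\sigma'}_\theta E_p]
\]
for small $t$. The value and the derivative of $m_E(\sigma_t)$ at $t=0$ are obtained by evaluating $Z_a$ and $Z'$ on these classes in \eqref{mass}.
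\end{proof}

\section{Contractibility of $\Stab^\dagger\cT$}\label{contr}

The proof has three parts:
\begin{enumerate}
\item A sum of masses serves as a Morse function, provided that its set of descending directions at every point $p$ is empty or contractible.
\item This reduces the problem to the sets $\{g<0\}$ for $g\in\cG(\cC)$. Their components are contractible by (i) and induction on the rank.
\item Their connectedness is reduced to the case of a vertex by Lemma \ref{split}.
\end{enumerate}

\subsection{Morse lemma}

In the case of $\Stab^\dagger\cT$, let $f=\sum m_{E_i}$, where the classes of the $E_i$ span $\Lambda$, and put $c_0=\infty$. In the local case, let $f=g+|Z|^2/2$ with $g\in\cG(\cC)$, and put $c_0=0$. In both cases $f$ is bounded below, and its sublevel sets have bounded images in $\bD$. The proof below adapts Kashiwara's non-characteristic deformation argument \cite[\S2.7]{KS}.

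\begin{lemma}\label{morse}
Assume that $\{g'<0\}$ is empty or contractible whenever $f(p)<c_0$ and $g'\in\cG(\cC_p)$. Then every component of $\{f<c_0\}$ is contractible, and contains at most one component of $\{f<c\}$ for each $c<c_0$.
\end{lemma}

\begin{proof}
By Lemma \ref{expand}, the derivative of $f$ along a ray at $p$ is $\lambda(w)+g'(\sigma')$, with $\lambda$ linear and $g'\in\cG(\cC_p)$. By convexity along rays, $U_p\cap\{f<f(p)\}$ is homotopy equivalent to $\{\lambda+g'<0\}$, and $U_p\cap\{f<t\}$ is homotopy equivalent to $U_p$ for $t>f(p)$. So the second set is contractible. For $f(p)<c_0$ the first is contractible too, unless it is empty.

If it is empty, call $p$ a \emph{local minimum}. Then $\lambda=0$. So $a$ is a critical point on $\bD_p$ of the convex function $\sum|Z(v_j)|$, to which a linear term and $|Z|^2/2$ are added in the local case. The Hessian is positive definite; in the global case this follows from \eqref{hess}, because the $v_j$ span $R_p^\perp$. There are countably many such functions, so the local minima lie over a countable subset of $\bD$.

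Take cohomology with coefficients in any local system on $\{f<c_0\}$. We claim that for $s<c_0$,
\begin{equation}\label{germ}
\varinjlim_{t>s}H^k(\{f<t\},\{f<s\})=0\qquad(k\ge1).
\end{equation}
Push the relative cochain complexes forward to $\bD$. Their supports lie in one compact set, so the limit is the hypercohomology of the limit complex of sheaves. Consider its stalk at $a$. By the last sentence of Lemma \ref{expand}, the points $p$ over $a$ with $f(p)>s$ contribute nothing once the ball and $t-s$ are small. By the first paragraph, neither do the others, except for local minima with $f(p)=s$, which contribute in degree $0$. So the limit is a sheaf with countably many non-zero stalks. Such a sheaf is soft, since every closed set has arbitrarily small neighbourhoods whose boundaries avoid a given countable set. This proves \eqref{germ}.

By \cite[Proposition 1.12.6]{KS}, all maps of a projective system $(M_s)$ indexed by $\bR$ are injective (resp.\ surjective) if the maps $\varinjlim_{t>s}M_t\to M_s\to\varprojlim_{r<s}M_r$ are so for every $s$. Apply this to $M_s=H^k(\{f<s\})$. For $k=0$, the restriction maps are surjective, which is the second assertion. For $k\ge1$, induction and the Milnor sequence show that they are injective, so $H^k(\{f<s\})=0$ for all $s\le c_0$. The vanishing of $H^1$ for every local system forces the fundamental groups to be trivial, and the lemma follows.
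\end{proof}

\subsection{Main technical theorem}

\begin{theorem}\label{local}
For every ADE category $\cC$ and every $g\in\cG(\cC)$, the set $\{g<0\}\subset\Stab\cC$ is empty or contractible.
\end{theorem}

\begin{proof}
We use induction on the rank, the case of rank zero being empty. The point over the origin has $f(p)=0$, and all other points have $\cC_p$ of smaller rank. So Lemma \ref{morse} applies to $f=g+|Z|^2/2$. By scaling, $\{f<0\}\subset\{g<0\}$ is a homotopy equivalence. It remains to prove that $\{g<0\}$ is connected. Write $\sigma\sim_g\tau$ if $\sigma$ and $\tau$ lie in one component of this set.

\begin{step}\label{lc}
If $g_0,g_1\in\cG(\cC)$ are both negative at $\sigma$ and at $\tau$, then $\sigma\sim_{g_0}\tau$ if and only if $\sigma\sim_{g_1}\tau$.
\end{step}

Put $g_u=(1-u)g_0+ug_1$ and $f_u=g_u+|Z|^2/2$. After scaling, $f_u(\sigma),f_u(\tau)<-\eta$ for some $\eta>0$ and all $u\in[0,1]$. The set of $u$ with $\sigma\sim_{g_u}\tau$ is open. Let $u_k\to u$ be a sequence in it. By Lemma \ref{morse}, $\sigma$ and $\tau$ are joined by a path in $\{f_{u_k}<-\eta\}$, where $|Z|$ is bounded independently of $k$. We can write $g_{u_k}=(1-\epsilon_k)g_u+\epsilon_kg_i$ with $i\in\{0,1\}$ and $\epsilon_k\to0$. Since $g_i\ge-c|Z|$, the function $g_u$ is negative on this path for large $k$. So the set is also closed.

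\medskip
For a heart $H$, let $\Omega_\theta(H)$ be the convex set of stability conditions with heart $H=\cP(\theta,\theta+1)$. If $H\to H'$, then $\Omega_\theta(H)$ meets $\Omega_{\theta+1/2}(H')$: take $\Im(e^{-i\pi\theta}Z)$ positive on the simple objects of $H$, and $-\Re(e^{-i\pi\theta}Z)$ positive on those of $H'$.

Let $v=Q(a)$ be a vertex. Call $\sigma$ \emph{$v$-standard} if no root has phase $a$, the object $v$ is its own labelled factor, and $g_v(\sigma)<0$. The first two conditions say that $\sigma\in\Omega_{a-1}(H)$, where $Q$ has $H$-amplitude $[1,2]$.

\begin{step}
The $v$-standard points lie in one component $K(v)$ of $\{g_v<0\}$.
\end{step}

On such an $\Omega_{a-1}(H)$, the function $g_v=\Re(e^{-i\pi a}Z(Q))$ is linear, so its negative part is connected. If $Q$ has $H'$-amplitude $[1,1]$, then $-[Q]$ is a non-zero dominant weight, and hence $g_v<0$ on all of $\Omega_{a-1/2}(H')$. So that negative part meets $\Omega_{a-1/2}(H')$ for every such $H'$ with $H\to H'$. There is at least one such $H'$, by Lemma \ref{descent}(ii).

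Any two hearts for which $Q$ has amplitude $[1,1]$ are joined by tilts through such hearts. To see this, apply Lemma \ref{descent}(i), with $Q'[-1]$ the silting object of the second heart. This proves the step.

\begin{step}\label{pair}
If $v_1,v_2$ are vertices and $v_1\oplus v_2$ is rigid, then $K(v_1)$ meets $K(v_2)$.
\end{step}

We may assume $v_i=Q_i(a_i)$ with $a_1\le a_2<a_1+1$. If $a_1=a_2$, then $Q_1\oplus Q_2$ has amplitude $[1,1]$ for some heart, and we are done. Otherwise rigidity gives $\Hom^{>0}(Q_1,Q_2)=\Hom^{>1}(Q_2,Q_1)=0$. So there is a heart $H$ for which the amplitudes are $[1,1]$ and $[1,2]$. On $\Omega_{a_2-1}(H)$ each $v_i$ is its own labelled factor. Write $Z=e^{i\pi(a_2-1)}(x+iy)$ and $\delta=a_1-a_2+1\in(0,1)$. Then
\[
g_{v_2}=-x(Q_2),\qquad g_{v_1}=x(Q_1)\cos\pi\delta+y(Q_1)\sin\pi\delta,
\]
with $[Q_2]\ne0$ and $y(Q_1)<0$. Both are negative for suitable $x$ and large $y$.

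\begin{step}\label{one}
For a vertex $v$, we have $\{g_v<0\}=K(v)$.
\end{step}

Let $g_v(\sigma)<0$. We may assume that no root has a label as its phase. The ratio $r=g_v(\sigma)/\size v$ takes finitely many negative values on vertices, and we use induction on it. Suppose that $\sigma$ is not $v$-standard. Put
\[
\gamma(F)=r\size F-g_F(\sigma),\qquad\kappa(F)=e(v,F)+e(F,v).
\]
The functions $-\gamma$ and $\kappa$ are admissible and vanish at $v$. By \eqref{factors}, $\gamma$ is positive on the labelled factor of $v$, and hence on some elementary object.

Let $\nu$ be the minimum of $\kappa/\gamma$ over the elementary objects with $\gamma>0$, attained at $F$. Then $\kappa-\nu\gamma\ge0$ everywhere by Lemma \ref{split}(i). If $\nu>0$, there is a non-split extension between $F$ and some $v\{k\}$, on which this function is negative. Hence $\nu=0$.

Take $M$ larger than all values of $\gamma$ on elementary objects. By Lemma \ref{split}(ii), $M\kappa-\gamma$ is negative at a vertex $v'$. Then $v\oplus v'$ is rigid and $v'$ has a smaller ratio, so $\sigma\in K(v')$. Step \ref{pair} gives $\rho\in K(v)\cap K(v')$, and Step \ref{lc} gives $\sigma\sim_{g_v}\rho$.

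\begin{step}
The set $\{g<0\}$ is connected.
\end{step}

Let $g(\sigma),g(\tau)<0$. By Lemma \ref{split}(ii), the same holds for $g_F$ with $F$ a rigid sum of vertices. By Carath\'eodory's theorem in $\bR^2$, it holds for a non-negative combination $g'$ of $g_{v_1}$ and $g_{v_2}$, for two summands $v_1,v_2$ of $F$. Take $\rho\in K(v_1)\cap K(v_2)$. One of the $g_{v_i}$ is negative at $\sigma$, so Steps \ref{one} and \ref{lc} give $\sigma\sim_{g'}\rho$. Likewise $\tau\sim_{g'}\rho$. Now Step \ref{lc} gives $\sigma\sim_g\tau$.
\end{proof}

\subsection{The proof of the contractibility of $\Stab^\dagger\cT$}

By Theorem \ref{local} and Lemma \ref{morse}, the quotient of $\Stab^\dagger\cT$ by $\widetilde{GL}{}_2^+(\bR)$ is contractible. The group is contractible and acts freely and properly, so $\Stab^\dagger\cT$ is contractible.

\section{Connectedness of $\Stab\cT$}\label{conn}

We argue in four stages:
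\begin{enumerate}
\item Every component of $\Stab\cT$ has a point over $P_0$.
\item At a minimum of $m_E$ on such a component, masses are bounded by dimensions of Hom spaces.
\item On $\Stab^\dagger\cT$ there are large semistable objects of phases $0$ and $1/2$ with almost no morphisms between them.
\item For their direct sum $E$, the minimum leads to a point of $\Stab^\dagger\cT$.
\end{enumerate}

\subsection{Perturbation lemma}

\begin{lemma}\label{perturb}
Every component of $\Stab\cT$ meets the preimage of $P_0$.
\end{lemma}

\begin{proof}
Take $\sigma$ in the component such that $y$ vanishes on no non-zero class. Put $\hat A=v(A)/x(A)$. Let $K\subset y^\perp$ be the compact set of limits of $\hat A$ for stable objects $A$ whose phases tend to $0$.

We claim that all pairings between elements of $K$ are non-negative. Otherwise there are $c>0$ and stable $A,A'$, with phases arbitrarily near $0$, such that $(\hat A,\hat A')<-c$. Near $\sigma$, every stable object with phase near $0$ has large norm, and so satisfies $\hat A^2\ge-c/2$. Hence $(\hat A-\hat A')^2\ge c$. Move $y$ in the bounded direction $\pm(\hat A-\hat A')$, so that the slopes $y/x$ of $A$ and $A'$ approach each other at rate at least $c$.

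When one of the two objects becomes strictly semistable, replace it by a stable factor for which the inequality persists, and continue. This happens finitely often, since $x(A)+x(A')$ drops by a definite amount. The total deformation is bounded by a constant times the initial difference of slopes, so we stay near $\sigma$. We end with stable objects of equal phase and negative pairing. They are isomorphic, which contradicts $\hat A^2\ge-c/2$.

Put $x'=x+\lambda w$ with $w\in K$ and $\lambda>0$. If $K$ is empty, let $x'$ be arbitrary. We show that the segment $x_s$ from $x$ to $x'$ lifts to $\Stab\cT$. The heart is constant along a lift, and it suffices to bound the support constant.

Since $x_s\ge1$ on $K$, there are $\epsilon,c>0$ such that $x_s\ge c\|\cdot\|$ on $\cP_\sigma(0,\epsilon)$, $-x_s\ge c\|\cdot\|$ on $\cP_\sigma(1-\epsilon,1)$, and $y\ge c\|\cdot\|$ on $\cP_\sigma[\epsilon,1-\epsilon]$. Let $A$ in the heart be semistable for $x_s+iy$, and suppose by symmetry that $x_s(A)\le0$. Then $A$ has no quotient in $\cP_\sigma(0,\epsilon)$. The last two estimates now bound $\|v(A)\|$ by a fixed multiple of $|x_s(A)|+y(A)$, as required.

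For large $\lambda$ we have $x'^2=x^2+2\lambda+\lambda^2w^2>0$. After a rotation and a perturbation, we may thus assume $y^2>0$. A second application makes the projection of $x'$ to $y^\perp$ positive. The resulting central charge lies in $P_0$.
\end{proof}

\subsection{An inequality for masses}

Let $\cS$ be any component as in the global case of \S\ref{near}. Suppose that the sublevel sets of $m_E$ have bounded images in $\bD$. By the last sentence of Lemma \ref{expand}, $\inf m_E$ is attained at a point $p$. With $v_j,\phi_j$ as in that lemma, put $\zeta_E=\sum|Z_a(v_j)|e^{2\pi i\phi_j}$, and similarly for other objects.

\begin{proposition}\label{ineq}
At the minimum $p$ of $m_E$, every $F\in\cT$ satisfies
\[
m_F(p)\,m_E(p)+\Re(\zeta_F\bar\zeta_E)\le2\hom^*(F,E).
\]
\end{proposition}

\begin{proof}
Put $\cC=\cC_p$. Filter $F$ and $E$ along one ray, as in Lemma \ref{expand}. Let $F_j$ and $E_i$ be the graded pieces, with labels $a_j$ and $b_i$. Let $w_j$ and $v_i$ be the projections of their classes to $R_p^\perp$, and write $\chi=\chi^\perp+\chi^R$ accordingly.

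By minimality, $g_{E_p}\ge0$, and $\sum e^{i\pi b_i}v_i$ lies in the complexification of the plane $a$. Hence
\begin{equation}\label{goal}
\sum_{i,j}(w_j,v_i)\cos\pi(b_i-a_j)=\sum_{i,j}|Z_a(w_j)Z_a(v_i)|\cos^2\pi(b_i-a_j).
\end{equation}
It suffices to show that the left-hand side is at most $\hom^*(F,E)$.

\setcounter{step}{0}
\begin{step}
Construction of a local correction term.
\end{step}

For a complex $M$, write $\chi^{I}(M)=\sum_{k\in I}(-1)^k\dim H^kM$. For filtered objects $G,G'$ of $\cM$ and $s\in(0,1)$, let $L^s$ be the fibre of $L\to\bar L_{\le s}$. There is a triangle $L_{>s}\to L^s\to(L_\cC)_{\le s}$. For $N\gg0$, put
\[
\psi_s(G,G')=\chi^R_{>s}+\chi^{\le N}\bigl((L_\cC)_{\le s}\bigr)-\chi^{[1,N]}(L^s),
\]
where $\chi^R_{>s}$ is the sum of $\chi^R$ over the pairs of graded pieces with gap $>s$.

This number is subadditive in each variable. Indeed, in the long exact sequences the connecting ranks in degree $N$ cancel, and only the rank from $H^0L^s$ to $H^1L^s$ remains. It also vanishes on $\mathcal N$, so it is a function on $\cW$. The number $\psi_s(G,E_p\{k\})$ is $0$ for $k\ll0$ and $(-1)^k\chi^R(G,E_p)$ for $k\gg0$. So we can define
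\[
A_s(G)=\sum_k\bigl(\psi_s(G,E_p\{k\})+\psi_s(G,E_p\{k-1\})\bigr),\qquad
A=\frac\pi2\int_0^1A_s\sin\pi s\,ds .
\]

\begin{step}
$A\ge0$.
\end{step}

The definition gives $\psi_s(G,G')+\psi_s(G,G'[-1])=\dim H^0L^s\ge0$. Let $D$ be the cone of the natural map $E_p\{-1\}\to E_p[-1]$. Its underlying object is zero. Subadditivity gives $A_s(G)\ge-\sum_k\psi_s(G,D\{k\})$. The last sum is subadditive in $G$, invariant under $\{1\}$ and zero on $\cC$. As $\bar\cM$ has finitely many indecomposable objects, it is at most $c\size G$. Moreover, $A$ is a positive combination of finitely many $A_s$, whose values are rational with bounded denominators. So $A$ is admissible, and by Lemma \ref{split}(ii) it suffices to treat a vertex $Q(a)$.

Choose $H$ for which $Q$ has amplitude $[1,1]$. The number $\psi_s(Q(a),G')$ depends only on the step of $G'$ at $a+s$, up to objects of $\cC$. So we may take this step to be the truncation $X$ for $a+s$ and $H[1]$. Then $L_{>s}$ lives in degrees $\le0$ and $(L_\cC)_{\le s}$ in degrees $\ge1$, so $\psi_s=\chi^R(Q,X)$.

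Comparison with \eqref{mass} shows that $A(Q(a))$ is the limit of $g_{E_p}(\sigma)$, where $\cP_\sigma(a)=H$ and $Z_\sigma\to-e^{i\pi a}\chi(Q,-)$. This limit is non-negative.

\begin{step}
$\chi^{\le0}\RHom(F,E)\ge\chi^\perp_{>s}+\psi_s(F_p,E_p)$.
\end{step}

Put $M=\RHom(F,E)$. There are filtered maps $L_\cC\to M\to L$. Let $M^+$ be the cone of the first, which is the Hom complex of $\cT/\cC$, and let $M^-$ be the fibre of the second.

For general $\theta$, the truncations $X^{\sigma_t}_\theta$ define a $t$-structure in the limit $t\to0$, and it restricts to $\cC$. The objects of $\cC$ in its heart are those killed by $\Im(e^{-i\pi\theta}Z_a)$, so they form a Serre subcategory. Hence the $t$-structure descends to $\cT/\cC$. On a graded piece of gap $u$, we therefore have $H^kM^+=0$ for $k+u<0$. By Serre duality, $H^kM\to H^kL$ is surjective for $k+u>1$, and $H^kM=0$ for $k+u>2$. So $H^kM^-=0$ for $k+u>2$.

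Let $M^s$ be the fibre of $M\to M^+_{\le s}$. There are triangles
\[
M_{>s}\to M^s\to(L_\cC)_{\le s},\qquad M^-_{>s}\to M^s\to L^s .
\]
Since $M^+_{\le s}$ lives in degrees $\ge0$, we have $\chi^{\le0}(M)\ge\chi^{\le0}(M^s)$. Since $M^-_{>s}$ lives in degrees $\le1$, we have $\chi^{[1,N]}(M^s)\le\chi^{[1,N]}(L^s)$. The first triangle computes $\chi^{\le N}(M^s)$, and the step follows.

\medskip
Now apply this to all shifts of $E$, and use $\dim H^kM=\chi^{\le0}(M[k])+\chi^{\le0}(M[k-1])$. For almost all $s$ we obtain
\[
\hom^*(F,E)\ge\sum_{i,j}(w_j,v_i)\operatorname{sign}\sin\pi(s-b_i+a_j)+A_s(F_p).
\]
Integration against $\frac\pi2\sin\pi s$ turns the sum into the left-hand side of \eqref{goal}.
\end{proof}

\subsection{Generic vanishing}

Fix a primitive $y\in\Lambda$ with $y^2>0$, and a primitive $x\in y^\perp$ with $x^2>0$. Walls for $y$ and root hyperplanes restrict $x$ only by a locally finite set of hyperplanes. So we can choose $x$ such that some $\tau\in\Stab^\dagger\cT$ with central charge $x/|x|+iy/|y|$ is on no wall for $y$. In this subsection, phases refer to $\tau$.

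By (K3), there is an infinite set $\mathfrak M$ of stable objects of class $y$ and phase $1/2$. For an iterated extension $E$ of $\ell(E)$ members of $\mathfrak M$, put $h_E(A)=\hom(E,A)/\ell(E)$. The closure of the set of these functions on $\cT$, for pointwise convergence, is compact and convex. Consider its elements $h$ with
\begin{equation}\label{null}
h(A)=h(A[2])=0\quad\text{for all }A\in\cP(1/2).
\end{equation}
They exist because $\mathfrak M$ is infinite. By Zorn's lemma, we can choose $h$ minimal among them for the pointwise order. The following is a two-dimensional analogue of vanishing theorems of Faltings \cite{F} and Crawley-Boevey \cite{CB}.

\begin{proposition}\label{gv}
The function $h$ vanishes on $\cP[1/2,1]$.
\end{proposition}

\begin{proof}
We say that $E$ is \emph{general} if $h_E$ lies in a sufficiently small neighbourhood of $h$. Multiples of general objects are general, so their lengths can be made equal.

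\setcounter{step}{0}
\begin{step}\label{unif}
If $h\le c$ on a bounded set $\mathfrak B$ of objects, then for every $\epsilon>0$ there are general $E$ with $h_E\le c+\epsilon$ on $\mathfrak B$.
\end{step}

The set $\mathfrak B$ is parametrized by a subspace of a scheme of finite type, of dimension $d$ say. On it the functions $h_E$ are upper semicontinuous and uniformly bounded. Choose general $E_1,\dots,E_m$ successively, so that the closed set $\{h_{E_i}\ge c+\epsilon/2\}$ contains no component of any intersection of the earlier ones. Then no point lies in more than $d$ of these sets. Take the direct sum, with equal lengths and $m$ large.

\begin{step}\label{comp}
Given $C$ and $\epsilon$, let $E_1,E_2$ be general of equal length $\ell$. There are subspaces $V\subset\Hom(E_1,C)$ and $W\subset\Ext^1(C,E_2)$, of codimension at most $\epsilon\ell$, with $W\circ V=0$.
\end{step}

For $\xi\in\Ext^1(E_2,E_1)$, the map $\partial_\xi\colon\Hom(E_1,C)\to\Ext^1(E_2,C)$ has rank at most $\epsilon\ell$. Otherwise the corresponding extensions would accumulate at some $h'\le h$ with $h'(C)<h(C)$. Take $\xi$ of maximal rank. Then every $\partial_{\xi'}$ maps $V=\ker\partial_\xi$ into the image of $\partial_\xi$. Let $W$ be the annihilator of this image, and use Serre duality.

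\begin{step}\label{bound}
There are constants $c_k$ such that $h(K[2])\le c_k$ for every $K\in\cP(-1/2,1/2]$ with $x(K)\le k$ whose stable factors satisfy $y\ge-y^2$.
\end{step}

By \eqref{null} and induction on $k$, we may assume that $K$ is stable with $x(K)=k>0$. The objects with $y(K)\le y^2$ form a bounded family. If $y(K)>y^2$ and $h(K[2])>0$, then $K$ surjects in $\cP(-1/2,1/2]$ onto a member of $\mathfrak M$. The kernel $K'$ satisfies $h(K[2])\le h(K'[2])$. Its part of phase $\le0$ is a shifted quotient of that member, so its factors satisfy $y\ge-y^2$. Either all these factors have $x<k$, or one has $x=k$ and smaller $y$ while the rest have $x=0$. Induction on $y(K)$ gives a uniform bound.

\begin{step}
$h(C)=0$ for $C\in\cP[1/2,1]$.
\end{step}

We work in the heart $\cP(0,1]$, by induction on $k=-x(C)$. By \eqref{null}, it suffices to exclude $C\in\cP(1/2,1]$ with $h(C)>0$. Call such an object \emph{bad}, and take $\epsilon<\min(1,h(C)/4)$.

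We first bound $y(C)$. The proper subobjects of $C$ in $\cP[1/2,1]$ have smaller $k$. So by Step \ref{unif} there is a general $E$ with $h_E\le\epsilon$ on all of them. The kernels $K$ of the surjective evaluation maps $E\otimes V_0\to C$, for $V_0\subset\Hom(E,C)$, form a bounded set. By Steps \ref{unif} and \ref{bound}, there is a general $E'$ with $h_{E'}(K[2])\le c_k+1$ for all of them, and with length $\ell=m\,\ell(E)$.

Apply Step \ref{comp} to $E^{\oplus m}$ and $E'$. Let $V_0$ be spanned by the components of the elements of $V$. Then $\dim V_0>\epsilon\,\ell(E)$, so $E\otimes V_0\to C$ is surjective. Since $W\circ V_0=0$, we have $\dim W\le\hom(K,E')$. Hence
\[
y(C)\,\ell\le\hom^1(C,E')\le(c_k+2)\ell .
\]

So we may choose a bad $C$ with $y(C)$ maximal. Let $E$ be general, and let $C_\xi$ be the extension of $C$ by $E$ given by $0\ne\xi\in\Ext^1(C,E)$. The part of $C_\xi$ of phase $>1/2$ surjects onto $C$, with non-zero kernel in $\cP(1/2)$. So this part is not bad, and $h(C_\xi)=0$. Choose a general $E'$, of length $\ell=m\,\ell(E)$, with $h_{E'}(C_\xi)\le\epsilon$ for all $\xi$.

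Apply Step \ref{comp} to $E'$ and $E^{\oplus m}$. Since $\hom^1(C,E)\ge\hom(E,C)$, we have $W\ne0$. Let $\xi$ be a non-zero component of an element of $W$. All of $V$ lifts to $C_\xi$, so $h_{E'}(C_\xi)\ge h(C)-2\epsilon$. This is a contradiction.
\end{proof}

\subsection{Comparison lemma}

\begin{lemma}\label{anchor}
Let $G$ lie in two bounded hearts $\mathcal A$ and $\mathcal B$ of $\cT$, and let $u=(G,-)$ be non-negative on both. Then $u(H^k_{\mathcal A}E)=u(H^k_{\mathcal B}E)$ for all $E$ and $k$.
\end{lemma}

\begin{proof}
For $A\in\mathcal B$, the space $\Hom^*(G,A)$ lives in degrees $0,1,2$. So \eqref{real} gives $u(H^k_{\mathcal A}A)=0$ for $|k|\ge2$. Lemma \ref{trunc}(ii), applied to the $\mathcal B$-truncation triangle of $E$, gives $u(\tau^{\mathcal A}_{\le0}E)\ge u(\tau^{\mathcal B}_{\le0}E)$. Equality holds by symmetry. Now apply this to the shifts of $E$.
\end{proof}

\subsection{The proof of the connectedness of $\Stab\cT$}

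By Lemma \ref{perturb}, it suffices to show that every component $\Sigma$ of the preimage of $P_0$ contains $\tau$.

By (K3), applied near $\tau$, there are objects $G_1,G_2,\ldots\in\cP_\tau(0)$ of class $x$ with $\hom(G_i,G_j)=\delta_{ij}$. Fix $F\in\mathfrak M$. For each $m$, we choose a general $E_y$ of length $\ell$ and put $E_x=\bigoplus_{i\le m}G_i^{\oplus b}$. By \eqref{null} and Proposition \ref{gv}, we can arrange that, as $m\to\infty$,
\[
\max_{i\le m}\hom(E_y,G_i[1]),\quad\hom(E_y,F),\quad\hom(F,E_y)
\]
are $o(\ell)$. We can also arrange $\hom(E_y,E_y)=o(\ell^2)$: take $E_y$ to be a sum of $m$ successively chosen general objects of equal length, and use \eqref{null}. After passing to multiples, $mb|x|\sim\ell|y|=:N$. Then $E=E_x\oplus E_y$ satisfies
\begin{align*}
\hom^*(E,E)&=2N^2+o(N^2),\\
\hom^*(E_y,F)&=\ell y^2+o(\ell),\qquad\hom^*(F,E)=O(N).
\end{align*}

On $\bD$ we have $|Z(x)|\ge|x|$ and $|Z(y)|\ge|y|$. The function $|Z(x)|+|Z(y)|$ is proper, and both equalities hold only at the plane $\langle x,y\rangle$. So $m_E$ has a minimum $p$, and $m_E(p)\ge2N-o(N)$. On the other hand, Proposition \ref{ineq} gives
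\[
m_E(p)^2+|\zeta_E|^2\le4N^2+o(N^2).
\]
Hence $m_E(p)\sim2N$ and $\zeta_E=o(N)$. The same proposition now gives $m_F(p)=O(1)$. The image of $p$ tends to $\langle x,y\rangle$, which lies on no root hyperplane. So we can move $p$ to some $\sigma\in\Sigma$ with
\[
Z_\sigma=x/|x|\pm iy/|y|,
\]
changing all masses by factors $1+o(1)$.

For some $i$, the $\sigma$-mass of $G=G_i$ is $|x|+o(1)$. The possible masses form a discrete set. So for large $m$ the factors of $G$ have phases in $2\bZ$. As $G$ is indecomposable, it is $\sigma$-semistable, and after an even shift of $\sigma$ its phase is $0$. Apply Lemma \ref{anchor} to $G$ and the two hearts $\cP(-1/2,1/2]$. It shows that all $\sigma$-factors $F_j$ of $F$ have phases in $1/2+\bZ$.

The $\sigma$-mass of $E_y$ is $N+o(N)$. So for the heart $\cP_\sigma(0,1]$ we have $\sum_k[H^kE_y]=\pm\ell y+o(\ell)$. Now \eqref{real} gives $\sum_j|y(F_j)|\le y(F)+o(1)$. For large $m$, all $y(F_j)$ are therefore positive. So $F$ is $\sigma$-semistable too, of some phase $\phi\in1/2+\bZ$, and Lemma \ref{anchor} applies to $F$ as well.

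The two applications of the lemma show the following for a $\tau$-stable object $A$ with phase in $[0,1/2]$. Its $\sigma$-factors with $x\ne0$ have phases in $(-1/2,1/2)$, and those with $y\ne0$ have phases in $(\phi-1/2,\phi+1/2)$.

By (K3), there is such an $A$ with phase in $(0,1/2)$, and it has factors of both kinds. If $|\phi|\ge3/2$, its only $\sigma$-phases are $0$ and $\phi$, which contradicts indecomposability. So $|\phi|=1/2$. The same argument for the interval $[1/2,1]$ gives $|\phi-1|=1/2$. Thus $\phi=1/2$, so $Z_\sigma=Z_\tau$ and $d(\sigma,\tau)\le1/2$. Hence $\sigma=\tau$. Together with \S\ref{contr}, this proves Theorem \ref{main}.

\end{document}
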